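\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,paralist,hyperref}

\renewcommand{\thesubsection}{\Alph{subsection}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{thmmain}{Theorem}
\renewcommand{\thethmmain}{\Roman{thmmain}}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand\Defn[1]{\emph{#1}}

\begin{document}

\title{A counting theorem for projectively unique polytopes\\ and a problem of Perles and Shephard}
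\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge4$, we show that there are $(n!)^{\gamma_d+o(1)}$ labeled combinatorial types of projectively unique $d$-polytopes with $n$ vertices, where $\gamma_d=(d+1)\lfloor d/2\rfloor-d$. This remains true if one prescribes the real number field over which they are defined. The same exponent bounds the number of all $d$-polytopes. On a logarithmic scale, projectively unique polytopes are therefore as numerous as polytopes in general.
\end{abstract}

The purpose of this paper is to determine how many projectively unique polytopes there are in a given dimension. Throughout, we write
\[k:=\lfloor d/2\rfloor\qquad\text{and}\qquad\gamma_d:=(d+1)k-d=d(k-1)+k.\]

\begin{thmmain}\label{thm:main}
Let $d\ge4$, and let $F\subset\R$ be a finite extension of $\QQ$. As $n\to\infty$, the number of labeled combinatorial types of projectively unique $d$-polytopes with $n$ vertices and field of definition $F$ is
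\[\exp\big(\gamma_d\,n\log n+O(n\log\log n)\big)=(n!)^{\gamma_d+o(1)}.\]
\end{thmmain}

A polytope is \Defn{projectively unique} if each combinatorial isomorphism from it to another polytope is induced by a projective transformation. It has \Defn{field of definition} $F$ if the subfields of $\R$ over which its combinatorial type can be realized are exactly those that contain $F$. A \Defn{labeled combinatorial type} is a face lattice on the vertex set $[n]=\{1,\dots,n\}$. Implicit constants may depend on $d$ and $F$.

Theorem~\ref{thm:main} gives a sharp quantitative answer to the following problem.

\begin{problem*}[Perles and Shephard \cite{PS}, cf.\ {\cite[Problem P-S]{AZ}}]
Are there only finitely many combinatorial types of projectively unique polytopes in each fixed dimension?
\end{problem*}

The answer is positive for $d\le3$ \cite[Sec.\ 4.8, Ex.\ 30]{Gru}. For $d=4$, McMullen and Shephard conjectured that there are exactly eleven types \cite{McM76}. Adiprasito and Ziegler \cite{AZ} found an infinite sequence in each dimension $d\ge69$, as well as sequences over any prescribed real number field in sufficiently high dimension. Adiprasito and Padrol \cite{AP} showed that projectively unique polytopes can have arbitrary algebraic faces, at the price of an unbounded dimension.

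\begin{rem*}
The automorphisms of a polytope act freely on its flags, so there are only $n^{O(1)}$ of them, and forgetting the labels lowers the exponent by one. Thus there are $(n!)^{5+o(1)}$ unlabeled projectively unique $4$-polytopes with $n$ vertices, for each field of definition $F$.
\end{rem*}

The second part of the paper shows that the construction behind Theorem~\ref{thm:main} is optimal even among all polytopes. Goodman and Pollack \cite{GP} and Alon \cite{Alon} bounded the number of labeled $d$-polytopes by $(n!)^{d^2+o(1)}$. Improving on Shemer \cite{She} and Padrol \cite{Pad}, the lower bound $(n!)^{d-2+o(1)}$ was obtained by Padrol, Philippe and Santos \cite{PPS}. The projectively unique polytopes of Theorem~\ref{thm:main} already exceed this lower bound for every $d\ge4$. The matching upper bound is the following.

\begin{thmmain}\label{thm:upper}
For $d\ge4$, there are at most $n^{\gamma_d n}(\log n)^{O(n)}$ labeled combinatorial types of $d$-polytopes with $n$ vertices.
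\end{thmmain}

Hence a proportion of at least $(\log n)^{-O(n)}$ of all types is projectively unique. The methods below do not decide whether this proportion is at least $2^{-O(n)}$.

\setcounter{subsection}{17}
\subsection{Rigid truncations of products of polygons}

We start from a product of $k$ polygons with $O(n/\log n)$ edges each and truncate it in two rounds. The first round uses few cuts and makes the product rigid. The second round uses almost $n$ cuts. Each of them passes through $d$ vertices of the product, so it preserves rigidity, and it can be chosen in about $n^{\gamma_d}$ ways.

Some ingredients have well-known precedents. Products with a common facet at infinity, and wedges, are among McMullen's constructions \cite{McM76}. Storing arithmetic in slopes associated with a polygon is an idea of Richter-Gebert \cite{RG}. Inversion replaces multiplication as in \cite{AAM}, and algebraic numbers are isolated between rational ones as in \cite{AP}.

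\subsubsection*{Polyhedra, realizations and rigid sets of facets}

Polarity preserves projective uniqueness and the field of definition, so we may construct polytopes with $n$ labeled \emph{facets}.

Let $W$ be the space of affine functions on $\R^d$. Let $\cG\subset W$ be a finite spanning set such that the constant $1$ is a nonnegative combination of $\cG$, and such that the polyhedron $\{g\ge0:g\in\cG\}$ has nonempty interior. The same inequalities define in $W^*$ the cone over a $d$-polytope $Q(\cG)$, the projective closure of the polyhedron. Its points at infinity are the recession directions, on which an affine function is evaluated through its linear part.

A \Defn{realization} of $Q(\cG)$ assigns to each facet-defining $g\in\cG$ an element $g'$ of a $(d+1)$-dimensional vector space $W'$, in such a way that the inequalities $g'\ge0$ define a pointed cone with the same labeled face lattice. A set $\cB$ of facet-defining functions is \Defn{rigid} if, for every realization, some linear isomorphism $W'\to W$ takes $g'$ to a positive multiple of $g$ for all $g\in\cB$. If the set of all facets is rigid, then $Q(\cG)$ is projectively unique.

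\subsubsection*{A polygon determined by its parallel chords}

Let $\xi(s):=(s,s^2)$. By restricting to this parabola, we identify affine functions on $\R^2$ with polynomials of degree at most $2$ in $s$. The chord $\{a,b\}$ from $\xi(a)$ to $\xi(b)$ has slope $a+b$. For each $u$, the \Defn{shift} $\xi(s)\mapsto\xi(s+u)$ extends to an affine automorphism of the plane.

Let $N$ be a large constant, let $E\ge2$, and put $m:=NE$ and
\[S:=\{2^ej:\ N\le j\le 2N,\ 0\le e<E\}=\{s_0<s_1<\dots<s_m\}.\]
Thus $s_{t+N}=2s_t$. We call $[N,2N]$ the \Defn{first block}. With $H:=s_m-s_{m-1}$, set
\[q_-(s):=\tfrac52(s-N)(s-N+5),\qquad q_+(s):=\tfrac52H^{-2}(s_m-s)(s_m+5H-s).\]
Let $\Pi$ be the unbounded convex polygon with vertex set $\xi(S)\cup X$ whose two unbounded edges lie on the lines $q_\pm=0$. Here $X$ is a finite set of points over the first block, to be chosen in Lemma~\ref{lem:field}. The polygon $\Pi$ is the epigraph of a convex piecewise linear function, and its projective closure has an edge at infinity.

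A \Defn{relation} is a pair of disjoint parallel chords between vertices of $\Pi$. The \Defn{standard relations} are $\{N,N+3\}\parallel\{N+1,N+2\}$ and, for $s=s_t$ with $t\ge4$ and $h=s_t-s_{t-1}$,
\begin{equation}\label{eq:std}
\{s-3h,s\}\parallel\{s-2h,s-h\},\qquad\{s-4h,s\}\parallel\{s-3h,s-h\}.
\end{equation}
All numbers that occur here belong to $S$.

Let $\Pi'$ be an unbounded convex polygon of the same combinatorial type as $\Pi$, and let $\xi'(s)$ be its vertex corresponding to $\xi(s)$. For a progression $c-2h,\dots,c+2h$ in $S$, choose a nonconstant affine function $q'$ with $q'(\xi'(c-h))=q'(\xi'(c+h))$, and define
\[\varrho(c,h):=\frac{q'(\xi'(c+2h))-q'(\xi'(c+h))}{q'(\xi'(c+h))-q'(\xi'(c))}.\]
The denominator is nonzero because no three vertices are collinear, and the value does not depend on the choice of $q'$.

\begin{lemma}\label{lem:parabola}
Suppose that the standard relations hold in $\Pi'$, and that $\varrho(c_1,1)=\varrho(c_2,2)$ for some $c_1,c_2$. Then, after an affine transformation, $\xi'(s)=\xi(s)$ for all $s\in S$.
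\end{lemma}

\begin{proof}
By the first relation and convexity, $\xi'(N+3)-\xi'(N)=\kappa\,(\xi'(N+2)-\xi'(N+1))$ for some $\kappa>0$. Define
\[\eta(s):=\begin{cases}(\cos\theta s,\sin\theta s)&\text{if }\kappa=1+2\cos\theta<3,\\ \xi(s)&\text{if }\kappa=3,\\ (\cosh\theta s,\sinh\theta s)&\text{if }\kappa=1+2\cosh\theta>3.\end{cases}\]
On each of these curves, chords with the same sum of parameters are parallel, and $\eta(N),\dots,\eta(N+3)$ satisfy the above equation with the same $\kappa$. So we may assume that $\xi'=\eta$ on $s_0,\dots,s_3$.

Suppose that $\xi'=\eta$ on the elements of $S$ below $s$. By \eqref{eq:std}, both $\xi'(s)$ and $\eta(s)$ lie on a prescribed line through $\xi'(s-3h)$ and on a prescribed line through $\xi'(s-4h)$. These lines are distinct, as no three vertices of $\Pi'$ are collinear. By induction, $\xi'=\eta$ on $S$.

If $\kappa<3$, we may take $q'(\eta(s))=\cos\theta(s-c)$, and find $\varrho(c,h)=1+2\cos h\theta$. Hence $\cos\theta=\cos2\theta$, that is, $\cos\theta\in\{1,-\frac12\}$, which contradicts $0<\kappa<3$. If $\kappa>3$, we obtain $\cosh\theta=\cosh2\theta$, which is also impossible. So $\kappa=3$.
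\end{proof}

The set $X$ serves only to introduce the field $F$. For $F=\QQ$ it is empty.

\begin{lemma}\label{lem:field}
There is a finite set $X\subset F^2$ whose coordinates generate $F$, with $\xi(\Z)\cup X$ in strictly convex position, and there are finitely many relations among these points, with the following property. If $\Pi$ has all points involved as vertices, the relations hold in $\Pi'$, and $\xi'=\xi$ on $S$, then the vertices of $\Pi'$ corresponding to $X$ coincide with those of $\Pi$.
\end{lemma}

\begin{proof}
Let $F=\QQ(\zeta)$ have degree $D\ge2$. We use three devices.

\smallskip\noindent\textbf{Staying on the parabola.} Whenever we add a vertex $\xi(\tau)$ with $\tau\notin\Z$, we also add $\xi(\tau+1)$ and the relations $\{\tau,a\}\parallel\{\tau+1,a-1\}$ for three integers $a$. Let $(x,y)$ and $(\bar x,\bar y)$ be the corresponding vertices of $\Pi'$. Then
\[(a^2-y)(a-1-\bar x)=((a-1)^2-\bar y)(a-x)\]
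for three values of $a$. The cubic terms cancel, so this is an identity in $a$. Dividing gives
\[a+x+\frac{x^2-y}{a-x}=a-1+\bar x+\frac{\bar x^2-\bar y}{a-1-\bar x}.\]
Thus $\bar x=x+1$. The two denominators then differ, so both numerators vanish. The two vertices are therefore $\xi(\tau')$ and $\xi(\tau'+1)$ for some real $\tau'$. For integers we put $\tau':=\tau$.

\smallskip\noindent\textbf{Linear equations.} A relation $\{\tau_1,\tau_2\}\parallel\{\tau_3,\tau_4\}$ forces $\tau_1'+\tau_2'=\tau_3'+\tau_4'$. For integers $a\neq0$ and $b$, the relation $\{\tau+a,b\}\parallel\{\tau,a+b\}$ gives $(\tau+a)'=\tau'+a$. Next,
\[\{\tau+a,\upsilon+b\}\parallel\{\tau+\upsilon+c,\ a+b-c\}\]
gives $(\tau+\upsilon)'=\tau'+\upsilon'$, where the integers $a,b,c$ are chosen to make the four entries distinct. By clearing denominators and adding vertices for partial sums, we can therefore impose any rational affine-linear equation satisfied by our parameters. The auxiliary vertices are determined by the original ones.

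\smallskip\noindent\textbf{Inversion.} Let $2<\tau<4$ and $p:=(1-\frac1{\tau-1},0)$. The first coordinate of $p$ lies in $(0,\frac23)$, so $\xi(\Z)\cup\{p\}$ is in strictly convex position. The chords from $p$ to $\xi(0),\xi(1),\xi(2)$ have the slopes
\[\sigma=0,\qquad\sigma=\tau-1,\qquad\sigma=4-4/\tau.\]
We add $p$, and we relate each of these chords to the corresponding chord $\{-5,5+\sigma\}$. We shift this group of points by a large integer $u$, so that no other new vertex lies over $(u-1,u+2)$, and tie the parameters $u+5+\sigma$ to $\tau$ and $1/\tau$ by linear equations. In $\Pi'$, the first two slopes determine the position of $p$ in terms of $\tau'$. The third one then forces $(1/\tau)'=1/\tau'$.

\smallskip
Now choose distinct large integers $b_1,\dots,b_D$, and put $\tau_j:=3+\zeta/b_j$. The $D+1$ numbers $1,1/\tau_1,\dots,1/\tau_D$ satisfy a nontrivial rational linear equation. We impose this equation, together with the definitions of $\tau_j$ and $1/\tau_j$. Then $\zeta'$ is a zero of a fixed rational function $a_0+\sum_j a_j/(3+Z/b_j)$ in $Z$. This function is nonzero because its terms have distinct poles.

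Finally, add vertices at rational parameters $\zeta^-<\zeta<\zeta^+$ that enclose no other zero, and fix them by linear equations. The vertices of $\Pi'$ occur in the same order as those of $\Pi$, so $\zeta^-<\zeta'<\zeta^+$. Hence $\zeta'=\zeta$, and this determines all of $X$.
\end{proof}

For $N$ large, an integer shift moves the configuration of Lemma~\ref{lem:field} into the middle of the first block. This completes the definition of $\Pi$.

\subsubsection*{Cuts that make the product rigid}

\begin{definition}[Gauges]
The following affine functions on $\Pi$ are the \Defn{gauges}.
\begin{compactenum}[(i)]
\item For each standard relation and each relation of Lemma~\ref{lem:field}: the function that equals $0$ on the lower chord and $15$ on the upper chord.
\item Two \Defn{ratio gauges} $15(s-c_h)^2/h^2$, for $h=1,2$ and integers $c_1,c_2$ in the first block. They take the values $0,15,60$ at $c_h$, $c_h\pm h$, $c_h\pm2h$, respectively.
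\item The two \Defn{end gauges} $q_\pm$. They take the values $0,15,60$ at $N,N+1,N+3$, and at $s_m,s_m-H,s_m-3H$, respectively.
\end{compactenum}
The \Defn{arc} $A(q)$ of a gauge $q$ is the set of vertices of $\Pi$ at which $q\le64$.
\end{definition}

Each gauge is nonnegative on the recession directions of $\Pi$. There is a constant $K$, independent of $N$ and $E$, such that every gauge is at least $-K$ on $\Pi$, every arc consists of at most $K$ consecutive vertices, and every vertex lies in at most $K$ arcs. Indeed, Lemma~\ref{lem:field} contributes a fixed finite configuration. All other gauges are copies of finitely many quadratics, rescaled by a step that is within a bounded factor of the local spacing of $S$.

For an integer $w$ in the first block, far from its ends and from $X$, let $p_w(s):=(s-w)^2$. This function is nonnegative on $\Pi$. The \Defn{window} at $w$ is the set of vertices with $p_w\le K+64$.

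We now fix $N$ so large that the first block contains three intervals $Z_1,Z_2,Z_3$, the \Defn{zones}, that are more than $K$ vertices apart and contain $K^2+1$ disjoint windows each. We also arrange that the arcs of the two ratio gauges are disjoint and meet no zone. Color the other gauges greedily with $K^2$ colors, so that gauges with intersecting arcs have different colors, and give one further color to both ratio gauges. In each zone, label the windows by the colors. To a gauge $q$ we assign the window of its color
\[\text{in }Z_2\text{ if }A(q)\text{ meets }Z_1,\qquad\text{in }Z_3\text{ if }A(q)\text{ meets }Z_2,\qquad\text{in }Z_1\text{ otherwise}.\]
In particular, the two ratio gauges have the same window.

Consider the product $\Pi^k\subset\R^{2k}$, and recall that $k\ge2$. Its vertices are the tuples $v=(v_1,\dots,v_k)$ of vertices of $\Pi$; we call $v$ \Defn{diagonal} if all $v_i$ are equal. Let $\cE_i$ be the set of edge functions of the $i$-th factor, and let $r_i^\pm$ be the directions of its unbounded edges.

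\begin{definition}[Locks and anchors]
For $i\in[k]$ and a gauge $q$ with window at $w$, the associated \Defn{lock} is the affine function
\[f(v):=q(v_i)+\sum_{j\ne i}p_w(v_j)-64.\]
Its \Defn{box} is the set of vertices $v$ with $v_i\in A(q)$ and all other $v_j$ in the window. Its \Defn{anchors} are the vertices $v$ such that $v_j=\xi(w\pm a)$ for one $j\ne i$, all remaining coordinates other than $v_i$ equal $\xi(w)$, and
\[(q(v_i),a)\in\{(0,8),\,(15,7),\,(60,2)\}.\]
\end{definition}

A lock vanishes at its anchors, and it is positive at all vertices outside its box.

\begin{lemma}\label{lem:locks}
The boxes are pairwise disjoint and contain no diagonal vertex. An affine function that vanishes at all anchors of a lock is a multiple of that lock.
\end{lemma}

\begin{proof}
Two locks with the same $i$ have disjoint arcs or disjoint windows. If the boxes of two locks with different $i$ meet, then the arc of each meets the window of the other. But an arc meets at most one zone, and if it meets $Z_a$, then its window lies in $Z_{a+1}$, with indices modulo $3$. So we would get $a+2\equiv a$, which is false. Likewise, no arc meets its own window, so no box contains a diagonal vertex.

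Write an affine function that vanishes at the anchors as $\tilde q(v_i)+\sum_{j\ne i}\tilde p_j(v_j)$, with $\tilde p_j(w)=0$. Comparing the anchors with $a=8$ shows that $\tilde p_j=\alpha p_w$, with $\alpha$ independent of $j$. Then $\tilde q=\alpha(q-64)$ at all vertices with $q\in\{0,15,60\}$. There are at least three of these, so the equality holds identically.
\end{proof}

For $d=2k$, let $\cB_d$ consist of the constant $1$, the sets $\cE_1,\dots,\cE_k$, and all locks. An affine function on $\R^{2k}$ is \Defn{admissible} if it is positive at all anchors, all diagonal vertices and all directions $r_i^\pm$.

For $d=2k+1$, we work with $\Pi^k\times[0,1]$ and call the last coordinate $z$. We obtain $\cB_d$ from $\cB_{2k}$ by replacing $1$ with $z$ and $1-z$. A function is admissible if its restrictions to $z=0$ and to $z=1$ are. In both cases, $\#\cB_d=O(m)$.

\begin{prp}\label{prp:rigid}
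Let $\cG$ consist of $\cB_d$ and finitely many admissible functions. Then the elements of $\cB_d$ define distinct facets of $Q=Q(\cG)$, and they form a rigid set. Every subfield of $\R$ over which $Q$ is realizable contains $F$.
\end{prp}

\begin{proof}
Assume first that $d=2k$. All anchors, diagonal vertices and directions $r_i^\pm$ satisfy all inequalities, so they are vertices of $Q$. Near a diagonal vertex, $Q$ coincides with $\Pi^k$; hence the elements of the $\cE_i$ define facets. The $r_i^\pm$ span the hyperplane at infinity, so $1$ defines a facet. By Lemma~\ref{lem:locks}, the locks define further distinct facets. Now fix a realization of $Q$.

\smallskip\noindent\textbf{The product structure persists.} The elements of $\cG$ that vanish at the point $\sum_{j\ne i}(r_j^++r_j^-)$ of $Q$ are exactly those of $\cE_i\cup\{1\}$. Here we use that a lock depends on every factor. They therefore define a face whose face figure is the projective closure of $\Pi$. In the realization, their counterparts span a $3$-dimensional space $W_i'$ and define a polygon of the same type.

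The spaces $W_i'$ span $W'$, because the facets at a diagonal vertex have no common point with the facet at infinity. Counting dimensions, we get $W'/\langle1'\rangle=\bigoplus_iW_i'/\langle1'\rangle$. So in the affine chart $1'=1$, the counterparts of $\cE_1,\dots,\cE_k$ define a product $\Pi_1'\times\dots\times\Pi_k'$ of unbounded polygons. A vertex of $\Pi^k$ that survives in $Q$ is realized by the corresponding vertex of this product, and the same holds for the $r_i^\pm$.

\smallskip\noindent\textbf{The vertices of the polygons are rigid.} Let $f$ be the lock for $i$ and $q$. Write $f'=q'+\sum_{j\ne i}p_j'$ according to the factors, abbreviate the value of $p_j'$ at the vertex $\xi'(s)$ of $\Pi_j'$ by $p_j'[s]$, and normalize $p_j'[w]=0$. The anchors show that, at the vertices where $q$ equals $0$, $15$ or $60$, the function $q'$ equals
\begin{equation}\label{eq:levels}
-p_j'[w\pm8],\qquad-p_j'[w\pm7]\qquad\text{or}\qquad-p_j'[w\pm2],
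\end{equation}
respectively, for both signs and all $j\ne i$. If $q'$ were constant, then each $p_j'$ would take the same value at four vertices, and we would get $f'=0$. So $q'$ is not constant. It follows that all relations hold in $\Pi_i'$.

For a ratio gauge, \eqref{eq:levels} gives in $\Pi_i'$
\[\varrho(c_h,h)=\frac{p_j'[w+2]-p_j'[w+7]}{p_j'[w+7]-p_j'[w+8]}.\]
Here $p_j'$ is nonconstant and satisfies $p_j'[w-8]=p_j'[w+8]$, so the right-hand side depends only on $\Pi_j'$ and $w$. As the two ratio gauges share their window, $\varrho(c_1,1)=\varrho(c_2,2)$. By Lemmas~\ref{lem:parabola} and~\ref{lem:field}, we may transform each factor affinely so that $\Pi_i'$ and $\Pi$ have the same vertices.

\smallskip\noindent\textbf{The remaining facets are rigid.} By Lemma~\ref{lem:locks}, $f'$ is now a multiple of $f$ for every lock $f$. The lock for $i$ and $q_\pm$ vanishes at the vertex $r_i^\pm$ of $Q$. Thus the unbounded edges of $\Pi_i'$ have the same directions as those of $\Pi$, and $\Pi_i'=\Pi$. All the multiples are positive, as one sees at the diagonal vertices. So $\cB_d$ is rigid.

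The normalizing affine maps are determined by the images $\xi(s_0),\xi(s_1),\xi(s_2)$ of three vertices. They are therefore defined over any field over which the realization is defined. Such a field contains the coordinates of $X$, and hence $F$.

\smallskip\noindent\textbf{Odd dimensions.} Let $d=2k+1$. The faces $z=0$ and $z=1$ of $Q$ are $2k$-polytopes of the kind just treated. This gives the claims on facets and on fields. For a given realization, it also gives isomorphisms
\[A_0:W'/\langle z'\rangle\to W/\langle z\rangle,\qquad A_1:W'/\langle(1-z)'\rangle\to W/\langle1-z\rangle,\]
which take the class of $g'$ to a positive multiple of the class of $g$, for all $g\in\cB_d$. They induce isomorphisms $\bar A_0,\bar A_1$ from $W'/\langle z',(1-z)'\rangle$ to $W/\langle1,z\rangle$, the space of linear functions on $\R^{2k}$.

The linear parts of all edge functions and locks are eigenvectors of $\bar A_0\bar A_1^{-1}$, with positive eigenvalues. The edge functions show that this map is scalar on each of the $k$ factors, and any lock shows that the scalars agree. After rescaling $A_1$, we have $\bar A_0=\bar A_1$. Each of $W'$ and $W$ is the fiber product of its two quotients over the common quotient, so $A_0$ and $A_1$ glue to an isomorphism $W'\to W$. It takes $z'$ and $(1-z)'$ to positive multiples of $z$ and $1-z$. Any other $g\in\cB_d$ is nonzero in $W/\langle1,z\rangle$, so its two multipliers agree, and $g'$ is taken to a positive multiple of $g$.
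\end{proof}

\subsubsection*{Cuts that carry information}

From now on, $n$ is large, and
\[E:=\lfloor n/\log n\rfloor,\qquad m=NE,\qquad\ell:=\lfloor n/\log^3n\rfloor.\]
We give the vertex $\xi(s_t)$ the \Defn{index} $t$, and all points of $X$ the index $0$. Each vertex of $\Pi^k$, or of $\Pi^k\times[0,1]$, then has an index vector $t\in\{0,\dots,m\}^k$.

\begin{definition}[Positions and pins]\label{def:pins}
A \Defn{position} is a vector $a\in\Z^k$ with $\frac{2i}{2k+2}m\le a_i\le\frac{2i+1}{2k+2}m$ for all $i$. A \Defn{system of pins} at $a$ consists of one vertex $v^{i,\epsilon}$ of $\Pi^k$ for each $i\in[k]$ and $\epsilon\in\{0,1\}$, whose index vector satisfies
\[t_i=a_i+\epsilon,\qquad a_j-3\ell\le t_j<a_j-2\ell\quad(j\ne i).\]
If $d$ is odd, these pins are placed at $z=0$. There is then one more pin $(v^*,1)$, whose index vector satisfies $t_1=a_1$ and $a_j-2\ell\le t_j<a_j-\ell$ for $j\ne1$.
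\end{definition}

A system has $d$ pins. It is given by its position and by $d(k-1)$ \Defn{offsets} $t_j-a_j$, with $\ell$ choices for each. The two terms of $\gamma_d=k+d(k-1)$ come from these two kinds of choices.

\begin{lemma}\label{lem:pins}
There is a constant $b$ such that the following holds for large $n$.
\begin{compactenum}[\rm(i)]
\item Each system of pins spans a hyperplane, which is defined by an admissible function $f$ with rational coefficients.
\item This function is positive at every vertex whose index vector is not in
\[U(a):=\{t:\ |t_i-a_i|\le b\text{ and }|t_j-a_j|\le3\ell\text{ for some }i\ne j\}.\]
\item Each hyperplane arises from $O(1)$ systems.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $d$ be even. We look for $f$ in the form
\[f(v)=1+\sum_{i=1}^k\varphi_i(v_i),\qquad\varphi_i(s)=\alpha_iu^2-\beta_iu,\quad u=s/s_{a_i}.\]
Put $\rho_i:=s_{a_i+1}/s_{a_i}\in[1+\frac1{2N},1+\frac1N]$. At the pin $v^{i,\epsilon}$, the rescaled variable $u$ equals $\rho_i^\epsilon$ in the $i$-th factor, and it is $O(2^{-\ell/N})=o(1)$ in all others. So the equations $f(v^{i,\epsilon})=0$ are an $o(1)$-perturbation of a uniformly nonsingular linear system, whose solution is
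\[\varphi_i^0=(u-1)(u-\rho_i)/\rho_i-1.\]
They therefore have a unique solution, which is rational, and whose coefficients are within $o(1)$ of those of the $\varphi_i^0$. In particular, the pins span the hyperplane $f=0$.

The function $\varphi_i$ is $-1+o(1)$ at the indices $a_i$ and $a_i+1$. At the two neighboring indices it is at least $-1+\delta$, for a constant $\delta>0$. By convexity of $\Pi$, it strictly decreases along the boundary up to index $a_i$, and strictly increases from index $a_i+1$ on. In particular, $f$ is positive on the $r_i^\pm$. Also, $\varphi_i=o(1)$ at all indices below $a_i-\ell$. Since $S$ grows geometrically, there is a constant $b$ such that $\varphi_i>k$ at indices above $a_i+b$, and $\varphi_i>-1/k$ at indices below $a_i-b$.

\smallskip\noindent\textbf{Proof of (ii) and (i).} Let $v$ be a vertex with $f(v)\le0$ and index vector $t$. Then no $t_j$ exceeds $a_j+b$. Some $i$ has $\varphi_i(v_i)\le-1/k$, so $|t_i-a_i|\le b$. Suppose that $t\notin U(a)$; then $t_j<a_j-3\ell$ for all $j\ne i$. If $t_i\notin\{a_i,a_i+1\}$, we get $f(v)\ge\delta-o(1)>0$. If $t_i=a_i+\epsilon$, monotonicity gives $f(v)>f(v^{i,\epsilon})=0$. Both are contradictions, which proves (ii).

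An anchor has at most one coordinate beyond the first block, and the $a_i$ differ from $0$ and from each other by at least $m/(2k+2)\gg\ell$. So $U(a)$ contains the index vector of no anchor and of no diagonal vertex. Thus $f$ is admissible.

\smallskip\noindent\textbf{Proof of (iii).} The hyperplane determines the $\varphi_i$, and the location of their two smallest values determines $a$. The indices of the pin $v^{i,\epsilon}$ satisfy
\[\sum_{j\ne i}-\varphi_j(s_{t_j})=1+\varphi_i(s_{a_i+\epsilon}).\]
Each term on the left is positive and of order $\Theta(2^{(t_j-a_j)/N})$. The largest term is within a factor $k$ of the known sum, which leaves $O(1)$ possibilities for its $j$ and $t_j$. We subtract it and repeat.

\smallskip\noindent\textbf{Odd dimensions.} Let $f$ be the function just constructed from the $v^{i,\epsilon}$. By monotonicity, $f(v^*)<f(v^{1,0})=0$. The $d$ pins span the zero set of $f-f(v^*)z$, and this function is at least $f$ for $z\in[0,1]$. This gives (i) and (ii). The hyperplane determines $f$ and $f(v^*)$, so (iii) follows as before.
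\end{proof}

\paragraph*{Assembling the polytopes}

\begin{proof}[{\bf Proof of the lower bound in Theorem~\ref{thm:main}}]
Let $n':=n-\#\cB_d=n-O(n/\log n)$. We successively choose functions $f_1,\dots,f_{n'}$ as in Lemma~\ref{lem:pins}, each with a system of pins, so that each function is positive at the pins of all others.

Suppose that some have been chosen, and fix the offsets of the next system. By Lemma~\ref{lem:pins}(ii), it suffices to pick a position $a$ such that no new pin has its index vector in an earlier set $U(\cdot)$, and no earlier pin has its index vector in $U(a)$. Each earlier system excludes $O(\ell m^{k-2})$ positions. Since $n\ell=o(m^2)$, there remain $\Omega(m^k)$ positions. By Lemma~\ref{lem:pins}(iii), the number of available hyperplanes is therefore at least
\[\Omega\big(m^k\ell^{d(k-1)}\big)=n^{\gamma_d}(\log n)^{-O(1)}\]
in every step. As $n^{n-n'}=2^{O(n)}$, we obtain at least $n^{\gamma_dn}(\log n)^{-O(n)}$ sequences of hyperplanes.

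For each sequence, let $Q:=Q(\cB_d\cup\{f_1,\dots,f_{n'}\})$, with the elements of $\cB_d$ labeled in a fixed way. No pin has a coordinate in a window, so all locks are positive at the pins. Hence every pin is a vertex of $Q$, and the $f_j$ define $n'$ further distinct facets. By Proposition~\ref{prp:rigid}, $Q$ has exactly $n$ facets, and any realization can be normalized to agree with $Q$ on $\cB_d$.

Each pin is the intersection of $d$ facet hyperplanes from $\cB_d$, so it is at its original place in the normalized realization. The hyperplane of $f_j$ is spanned by its pins, so it is at its original place as well. Thus $Q$ is projectively unique. The same argument shows that two sequences with the same labeled face lattice coincide. Finally, $Q$ is defined over $F$, so its field of definition is $F$ by Proposition~\ref{prp:rigid}. The polars of the polytopes $Q$ are the required polytopes.
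\end{proof}

\setcounter{subsection}{2}
\subsection{Counting all polytopes}

We now prove Theorem~\ref{thm:upper}, which also supplies the upper bound in Theorem~\ref{thm:main}. The bounds of \cite{GP,Alon} count the sign patterns of all $\binom n{d+1}$ orientation determinants. We instead certify a face lattice by about $n^k$ polynomials, which depend on the polytope, and we show that only $dn$ of them have to be recorded.

The first lemma is a variant of Warren's bound \cite{War}. Its proof uses the standard passage from a closed semialgebraic set to a component of an algebraic set, cf.\ \cite[Ch.\ 13]{BPR}. A \Defn{sign condition} on a family $\cF$ of polynomials prescribes a sign in $\{-,0,+\}$ for each member of a subfamily, its \Defn{domain}.

\begin{lemma}\label{lem:compress}
Let $\cF$ be a finite family of integer polynomials of degree at most $\delta$ in $\nu$ variables, where $\delta\ge2$. Consider sign conditions whose solution sets in $\R^\nu$ are nonempty and pairwise disjoint. One can assign to each of them an algebraically independent subfamily of its domain, in such a way that no subfamily is assigned more than $(8\delta)^\nu$ times.

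In particular, $\cF$ has at most $(8\delta(\#\cF+1))^\nu$ sign vectors.
\end{lemma}

\begin{proof}
For a sign condition $\sigma$, let $K_\sigma$ be the compact set defined by $\|x\|^2\le\rho$ and by
\[f\ge\eta_f\ \text{ if }\sigma(f)=+,\qquad f\le-\eta_f\ \text{ if }\sigma(f)=-,\qquad-\varepsilon_f\le f\le\varepsilon_f\ \text{ if }\sigma(f)=0.\]
For large $\rho$, small $\eta_f>0$ and $\varepsilon_f=0$, these sets are nonempty and pairwise disjoint. By compactness, this remains true for small $\varepsilon_f>0$. We choose all these constants algebraically independent over $\QQ$.

Pick $x\in K_\sigma$ at which the set of tight inequalities is maximal under inclusion. Let $Z$ be the algebraic set given by the corresponding equations, and let $Z_0$ be its connected component through $x$. By maximality, no further inequality is tight at any point of $Z_0\cap K_\sigma$. So this intersection is open and closed in $Z_0$, and $Z_0\subset K_\sigma$. In particular, $Z_0$ determines $\sigma$.

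Assign to $\sigma$ the family $I$ of those members of $\cF$ that occur in the tight inequalities. Their values at $x$ are algebraically independent, so $I$ is algebraically independent, and $\#I\le\nu$. Given $I$, there are at most $2\cdot4^\nu$ choices for $Z$. Each has at most $\delta(2\delta-1)^{\nu-1}\le\frac12(2\delta)^\nu$ components, by Milnor's theorem \cite{Mil}.
\end{proof}

We use two classical estimates.
\begin{compactitem}[$\circ$]
\item A $d$-polytope with at most $n$ vertices has $O(n^k)$ complete flags. This follows from the Upper Bound Theorem \cite{McM70}, since pulling the vertices yields a simplicial polytope and does not decrease the number of flags.
\item For $M$ points in $\R^d$ and $a\ge0$, open halfspaces cut off $O(M^k(a+1)^{d-k})$ distinct subsets of size at most $a$ (Clarkson and Shor \cite{CS}). General position is not needed, as a small perturbation preserves all these subsets.
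\end{compactitem}

\subsubsection*{Samples, profiles and local certificates}

Let $P$ be a $d$-polytope with vertices $x_1,\dots,x_n\in\R^d$, and put $r:=\lceil n/\log n\rceil$. There is an affinely spanning \Defn{sample} $R\subset[n]$, with $\#R\le r$, such that every open halfspace missing $R$ contains at most $L=O(\log^2n)$ vertices. This is the $\varepsilon$-net argument of \cite{HW}: take $d+1$ affinely independent vertices and $r-d-1$ random ones, and apply the union bound to the $n^{O(1)}$ subsets cut off by halfspaces.

For an ordered $d$-tuple $B$ from $R$, let $g_B(y)$ be the orientation determinant of the points $x_i$, $i\in B$, and $y$. This is an affine function of $y$. The \Defn{profile} of $P$ consists of $R$, the signs of all orientation determinants on $R$, and the signs of all determinants formed by the coefficient vectors of $d+1$ functions $g_B$. These are $r^{O(1)}$ polynomials of bounded degree in at most $dr$ variables. By Lemma~\ref{lem:compress}, there are at most $2^nr^{O(r)}=2^{O(n)}$ profiles.

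Fix a profile. It determines the face lattice of $P_R:=\conv\{x_i:i\in R\}$. For each facet $G$ of $P_R$, fix a tuple $B$ such that $g_G:=g_B$ defines $G$ and is nonnegative on $P_R$. The $g_G$ generate the cone of all affine functions that are nonnegative on $P_R$, and we regard them as the vertices of a cross-section $P_R^*$ of this cone.

Fix a pulling triangulation of $P_R^*$; it depends only on the face lattice and an ordering of the vertices. Let $\cT$ be its set of $d$-simplices. They correspond to distinct complete flags, so $\#\cT=O(n^k)$. Every edge of $P_R^*$ lies in one of them.

The \Defn{conflict lists} of $P$ are
\[C(G):=\{j:\ g_G(x_j)<0\},\qquad C(\Delta):=\bigcup_{G\in\Delta}C(G)\quad(\Delta\in\cT).\]
They have size $O(L)$. A \Defn{local minor} is a square minor of one of the matrices
\[M_\Delta:=\big(g_G(x_j)\big)_{G\in\Delta,\ j\in C(\Delta)}.\]
We view it as an integer polynomial of bounded degree in the $dn$ coordinates. Let $\sigma_P$ be the sign condition that gives all local minors, and all orientation determinants on $R$, the signs that they have for $P$.

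\begin{lemma}\label{lem:certificate}
Let $x'=(x_1',\dots,x_n')$ satisfy $\sigma_P$. Then the subsets of $[n]$ that are zero sets of affine functions nonnegative on the whole configuration are the same for $x$ and for $x'$.
\end{lemma}

\begin{proof}
The orientations on $R$ agree. So the corresponding functions $g_G'$ define the facets of $P_R'$, and $\cT$ triangulates $(P_R')^*$.

We first show that $g_G(x_j)$ and $g_G'(x_j')$ have the same sign for all $G$ and $j$. This is clear for $j\in R$. For $j\notin R$, the vertex $x_j$ lies outside $P_R$, so $A:=\{G:g_G(x_j)<0\}$ is nonempty. The $1\times1$ local minors show that the signs agree on $A$ and on all neighbors of $A$ in the graph of $P_R^*$. Now $A':=\{G:g_G'(x_j')<0\}$ is the set of vertices of $(P_R')^*$ in an open halfspace, so it induces a connected subgraph. It contains $A$, and it contains no neighbor of $A$ outside $A$. Hence $A'=A$. In both configurations, a vertex with value zero is not a minimum, so it has a neighbor in $A$. All remaining signs are therefore positive in both.

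Let $h$ be an affine function that is nonnegative on $x$. Then $h=\sum_{G\in\Delta}\lambda_Gg_G$ for some $\Delta\in\cT$ and some $\lambda\ge0$. Corresponding maximal minors of the matrices $(\mathrm{Id}\mid M_\Delta)$ and $(\mathrm{Id}\mid M_\Delta')$ have equal signs. The two matrices thus define the same oriented matroid, and their row spaces contain the same sign vectors \cite[Ch.\ 3]{OM}. So there is a $\lambda'\ge0$ with the same support as $\lambda$ such that, for $h':=\sum\lambda_G'g_G'$, the numbers $h'(x_j')$ and $h(x_j)$ have equal signs for all $j\in C(\Delta)$.

For $j\notin C(\Delta)$, all terms in both sums are nonnegative, and the same terms vanish. Hence $h'$ is nonnegative on $x'$ and has the same zero set as $h$. The two configurations have the same conflict lists, so the argument also applies with $x$ and $x'$ exchanged.
\end{proof}

\paragraph*{Counting the certificates}

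\begin{proof}[{\bf Proof of Theorem~\ref{thm:upper}}]
Choose a realization and a sample for each labeled type. At the cost of a factor $2^{O(n)}$, we may fix the profile. By Lemma~\ref{lem:certificate}, the conditions $\sigma_P$ of distinct types have disjoint solution sets. Lemma~\ref{lem:compress} assigns to each $P$ an algebraically independent family $I_P$ in the domain of $\sigma_P$, and each family is assigned $2^{O(n)}$ times. We count the possible families in four steps.

\smallskip\noindent\textbf{The orientation determinants.} They involve at most $dr$ variables, so $I_P$ contains at most $dr$ of them. This gives $r^{O(r)}=2^{O(n)}$ possibilities.

\smallskip\noindent\textbf{The simplices.} The local minors in $I_P$ come from a set $\cD\subset\cT$ of at most $dn$ simplices. The number of choices for $\cD$ is at most
\[\sum_{i\le dn}\binom{O(n^k)}{i}\le n^{d(k-1)n}\,2^{O(n)}.\]

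\smallskip\noindent\textbf{Their conflict lists.} The simplices in $\cD$ involve $O(n)$ facets $G$. For $j\in[n]$, let $A_j$ be the set of those among them that have $j\in C(G)$, and put $a_j:=\#A_j$. Since $\#C(G)\le L$, we have $\sum_j(a_j+1)\le nL'$ for some integer $L'=O(L)$. There are at most $\binom{nL'}{n}\le(eL')^n$ such sequences $(a_j)$.

The profile determines the oriented matroid of the vectors $g_G$, and hence the sign vectors of all linear functions on them. So each $A_j$ is cut off by an open halfspace from one fixed configuration of $O(n)$ points in $\R^d$, which depends only on the profile and on $\cD$. By the Clarkson--Shor bound and the inequality of arithmetic and geometric means, the number of choices for $(A_1,\dots,A_n)$ with given sizes is at most
\[\prod_{j=1}^nO\big(n^k(a_j+1)^d\big)\le n^{kn}\,O(L')^{dn}.\]
Altogether, there are at most $n^{kn}(\log n)^{O(n)}$ possibilities for the lists $C(\Delta)$ with $\Delta\in\cD$.

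\smallskip\noindent\textbf{The minors.} Given these lists, the simplices in $\cD$ have $n(\log n)^{O(1)}$ local minors in total. At most $dn$ of them can be selected in $(\log n)^{O(n)}$ ways.

\smallskip
The product of the four bounds is $n^{(d(k-1)+k)n}(\log n)^{O(n)}=n^{\gamma_dn}(\log n)^{O(n)}$. This proves Theorem~\ref{thm:upper} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
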